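\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cn}{\operatorname{cn}}
\newcommand{\dn}{\operatorname{dn}}

\begin{document}

\title[Smooth billiards with Denjoy invariant curves]{Smooth billiards close to an ellipse can have Denjoy invariant curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Herman showed that an area-preserving twist map of class $C^{3-\e}$ can act on an invariant curve as a Denjoy counterexample. We prove that this also happens in class $C^\infty$, and already for billiards. For almost every $\alpha\in(0,1/2)$ we construct a strictly convex $C^\infty$ table, arbitrarily $C^2$-close to a given ellipse, with a $C^1$ invariant curve of rotation number $\alpha$ that contains a wandering interval. Moreover, every ellipse, including the circle, is a $C^\infty$-limit of tables having such a curve with a rotation number of constant type. The corresponding caustics have infinite length. The proof concentrates the action-angle parametrization of the ellipse at one point, step by step, and corrects the boundary only next to the emerging wandering interval.
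\end{abstract}

\maketitle

\section{Introduction}

A billiard ball in a convex plane domain moves along straight lines and leaves the boundary at the angle at which it arrived. Much of what is known about this system is expressed through its invariant curves. They confine the orbits, they produce the caustics of geometric optics, and their abundance is what integrability means. This article asks how irregular one such curve can be when the table itself is smooth.

We first fix the terminology; see \cite{Tab} for background. A \emph{table} is a bounded domain $\Omega\subset\R^2$ whose boundary is of class $C^\infty$ and has positive curvature. A state of the ball is a pair $(x,\psi)\in\partial\Omega\times(0,\pi)$, where $\psi$ is the angle between the velocity and the positive tangent at $x$. The billiard map sends each state to the state just after the next reflection. It is a $C^\infty$ twist map, it preserves $\sin\psi\,dx\wedge d\psi$, and its generating function is the length of the chord.

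An \emph{invariant curve} is a non-contractible simple closed curve in the phase space that is mapped onto itself. By a theorem of Birkhoff \cite{Bir}, it is a Lipschitz graph over $\partial\Omega$. It therefore defines a circle homeomorphism $g$, which sends each impact point to the next one, and it has a rotation number. The envelope of the chords from $x$ to $g(x)$, when it exists, is its \emph{caustic}.

\subsection{Integrable billiards and the regularity of invariant curves}

In an ellipse, each rotation number in $(0,1/2)$ belongs to an analytic invariant curve, on which $g$ is analytically conjugate to a rotation. The Birkhoff conjecture asserts that only ellipses are integrable. Bialy \cite{Bi} proved that a foliation of the whole phase space characterizes the disc. Local versions near ellipses were obtained in \cite{ADK,KS}. Huang, Kaloshin and Sorrentino \cite{HKS}, and then Koval \cite{Ko}, obtained local versions that use only caustics close to the boundary, and Bialy and Mironov \cite{BM} treated centrally symmetric tables. Two recent preprints \cite{OA1,OA2} announce the conjecture for all tables that are foliated near the boundary. According to the first of them, a merely continuous foliation by invariant curves already forces the boundary and the caustics to be analytic.

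So many invariant curves together are rigid and regular. Far less is known about a single one. The curves given by KAM theory \cite{La} are smooth and carry a rotation. For an arbitrary curve one only knows that $g$ is bi-Lipschitz, and this is not enough for Denjoy's theorem \cite{De}, which requires $\log g'$ to have bounded variation.

\begin{definition}
An invariant curve is a {\rm Denjoy curve} if its rotation number is irrational and $g$ has a wandering interval, that is, a non-empty open interval whose iterates are pairwise disjoint. In this case $g$ is not conjugate to a rotation.
\end{definition}

The following question goes back at least to Herman \cite{He}.

\medskip
\noindent{\bf Question.} {\it Can a $C^\infty$ area-preserving twist map have a Denjoy curve?}
\medskip

Herman \cite{He} constructed Denjoy curves for twist maps of class $C^{3-\e}$. In response to a related question of Mather, Arnaud \cite{Ar1,Ar2} obtained non-differentiable Denjoy curves for maps of class $C^1$ and $C^2$, and Avila and Fayad \cite{AF} obtained a non-differentiable curve with minimal dynamics for a $C^1$ map. In the opposite direction, Arnaud and Berger \cite{AB} proved that an irrational invariant curve of a $C^{1+\beta}$ twist map carries no hyperbolic measure. For billiards, non-smooth caustics of tables of low regularity appear in \cite{Kn,ArB}. To the best of our knowledge, no Denjoy curve was known for a twist map of class $C^3$, whatever the rotation number.

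We answer the question affirmatively, within the class of billiards. Write $\|t\|$ for the distance from $t$ to $\Z$. An irrational $\alpha$ is of \emph{Roth type} if $\inf_{q\ge1}q^{1+\gamma}\|q\alpha\|>0$ for every $\gamma>0$, and of \emph{constant type} if this holds for $\gamma=0$. Almost every number, and every algebraic irrational, is of Roth type. Circles count as ellipses throughout.

\begin{theorem}\label{thm1}
Let $\cE$ be an ellipse and let $\alpha\in(0,1/2)$ be of Roth type. There are $C^\infty$ tables, arbitrarily $C^2$-close to $\cE$, that have a Denjoy curve of class $C^1$ with rotation number $\alpha$. Their boundary can be taken to coincide with $\cE$ outside an arbitrarily short arc.
\end{theorem}

\begin{theorem}\label{thm2}
Every ellipse is a limit, in the $C^\infty$ topology, of tables that have a Denjoy curve of class $C^1$ whose rotation number is of constant type.
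\end{theorem}

\begin{corollary}\label{cor}
The caustics of these curves are continuous closed curves of infinite length.
\end{corollary}

\begin{remark}
({\it i}) Theorem \ref{thm1} applies to the golden number $(3-\sqrt5)/2$. Thus no Diophantine condition forces an invariant curve of a $C^\infty$ twist map to be $C^2$, or to carry a rotation. The global linearization theorems for circle diffeomorphisms have no analogue for twist maps.

\smallskip
({\it ii}) In Theorem \ref{thm1} one cannot ask for $C^\infty$-closeness. By the KAM theorem, a table $C^\infty$-close to $\cE$ has a smooth curve with rotation number $\alpha$, and a twist map has at most one invariant curve with a given irrational rotation number. In Theorem \ref{thm2} the rotation numbers tend to $1/2$.

\smallskip
({\it iii}) These results concern one curve and do not bear on the truth of the Birkhoff conjecture. They show that the regularity found for integrable tables is a property of the whole foliation, and fails for individual curves even in nearly circular domains.

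\smallskip
({\it iv}) We do not treat analytic tables, or rotation numbers that are not of Roth type. Since our curves are $C^1$, we also do not answer Mather's question on non-differentiable curves.

\smallskip
({\it v}) Prescribing the dynamics on a curve and then reading off the twist map is Herman's idea \cite{He}. Building the example by successive conjugations is in the spirit of Anosov and Katok \cite{AK}, although here the rotation number stays fixed. The change of variables in Section \ref{sec:chain} is a nonlinear form of the one used by Levi and Moser \cite{LM}. The new point is the choice of the places where the map is corrected, explained in the next section.
\end{remark}

\section{The strategy of the proof}

\subsection{A preliminary scheme for maps of standard type}

This subsection is heuristic and is not used later. Consider the recurrence
\[
x_{j+1}-2x_j+x_{j-1}=\varphi(x_j).
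\]
Every circle diffeomorphism $X$ defines a function $\varphi$ for which the sequences $x_j=X(\theta+j\alpha)$ are orbits, and these orbits fill an invariant curve. A Denjoy curve corresponds to a function $X$ with a jump. We obtain the jump as a limit of smooth functions $X_n$, each of which maps a tiny interval $J_n$ around $0$ onto an interval of almost fixed length.

To pass from $X_n$ to $X_{n+1}$, compose $X_n$ with a diffeomorphism of $J_n$ that stretches $J_{n+1}$ over almost all of $J_n$. Doing the same on $J_n+j\alpha$ for $|j|\le N_1$ only relabels orbits, and does not change $\varphi$. At some later time $N_2$ we must return to the old labels. Between these two times we keep $\varphi$ and solve a boundary value problem. The same is done for negative times. Then $\varphi$ has to be corrected only on the end intervals.

Let $\ell_j$ be the length of $X_n(J_n+j\alpha)$. The boundary value problem behaves like a chain of springs in series, of stiffness $\ell_j\ell_{j+1}$. Since $\sum\ell_j\le1$, a chain of $Q$ springs has total stiffness $O(Q^{-3})$. If the end intervals have length $\Lambda$, the correction of $\varphi$ has $C^k$-norm about
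\[
Q^{-3}\Lambda^{-k-1}.
\]
For typical end intervals $\Lambda\lesssim1/Q$, and only the first few derivatives are small. However, we may choose $N_1$ and $N_2$ among the times at which $J_n+j\alpha$ falls into $J_{n-1}$, right next to the future wandering interval. There $X_n$ is very steep, and $\Lambda=Q^{-o(1)}$. Then every derivative of the correction tends to zero.

\subsection{The actual scheme for billiards}

\noindent{\bf Step 1} (Section \ref{sec:ell}). We start from the action-angle parametrization of an elliptic billiard and choose the intervals $J_n$.

\smallskip
\noindent{\bf Step 2} (Section \ref{sec:chain}). We solve the nonlinear boundary value problem, with bounds that do not depend on the length of the chain. Each step of the induction loses derivatives, so we use Gevrey norms, in which this loss only costs a factor in the radius.

\smallskip
\noindent{\bf Step 3} (Sections \ref{sec:mirror} and \ref{sec:step}). We correct the boundary at the ends of the chains. This amounts to solving a differential equation. The corrected arc has to rejoin the ellipse, which imposes additional conditions. To meet them we use two consecutive chains, with two free parameters at their junction.

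\smallskip
\noindent{\bf Step 4} (Section \ref{sec:proof}). We pass to the limit.

\section{Elliptic billiard dynamics and the choice of scales}\label{sec:ell}

We identify $\R^2$ with $\mathbb C$ and put $\T=\R/\Z$. For a smooth map $f$ and $r>0$, define at each point
\begin{equation}\label{norm}
[f]_r=\sum_{k\ge1}\frac{r^k\,\|D^kf\|}{k!^2},\qquad |f|_r=|f|+[f]_r .
\end{equation}
When no point is specified, we take the supremum over the domain. Spaces of several real variables carry the maximum norm. The rules for products, compositions and derivatives are collected in Appendix \ref{app:gevrey}, and we use them without further comment.

\begin{definition}
An {\rm $\alpha$-parametrization} of a table $\Omega$ is a positively oriented diffeomorphism $\Gamma:\T\to\partial\Omega$ such that $(\Gamma(\theta+j\alpha))_{j\in\Z}$ is a billiard trajectory for every $\theta$.
\end{definition}

\subsection{The initial parametrization}

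Let $\cE$ have semi-axes $a\ge b$. For $0<\lambda<b$ put $k^2=(a^2-b^2)/(a^2-\lambda^2)$. Let $F(\cdot\,;k)$ and $K=K(k)$ be the incomplete and complete elliptic integrals of the first kind. The trajectories tangent to the confocal ellipse with squared semi-axes $a^2-\lambda^2$ and $b^2-\lambda^2$ are given by the $\alpha$-parametrization
\begin{equation}\label{G0}
\Gamma_0(\theta)=-a\sn(4K\theta)+ib\cn(4K\theta),\qquad
\alpha=\frac{F(\arcsin(\lambda/b);k)}{2K};
\end{equation}
see \cite{CF}, and compare \cite[Section 3.1]{HKS}. The number $\alpha$ increases from $0$ to $1/2$ with $\lambda$. At the point $-a\sin\phi+ib\cos\phi$, the angle $\psi\in(0,\pi/2)$ of these trajectories satisfies
\begin{equation}\label{angle}
\sin\psi=\lambda\,(a^2\cos^2\phi+b^2\sin^2\phi)^{-1/2}.
\end{equation}

Fix $c>0$ and a non-increasing function $D:(0,1)\to[2,\infty)$ such that $D(d)\to\infty$ and $\log D(d)=o(\log(1/d))$ as $d\to0$.

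\begin{definition}
A pair $(\alpha,d_0)$ is {\rm admissible} if the following hold.
\begin{itemize}
\item[(A1)] $\lambda\ge c$, and $\cos\psi\ge c$ on the arc $\Gamma_0([-d_0,d_0])$.
\item[(A2)] $[\log\Gamma_0']_{d_0}\le1$, and $L:=d_0|\Gamma_0'(0)|\ge c\,d_0$.
\item[(A3)] For every $d\le d_0$ there is an integer $Q(d)$ with two properties. Any $Q(d)$ consecutive points $j\alpha\in\T$ meet every closed interval of length $d$. The points $j\alpha$ with $|j|\le6Q(d)$ are at mutual distance at least $d/D(d)$.
\end{itemize}
\end{definition}

Note that $Q(d)\ge1/d$, and that $L$ is comparable to the length of the arc in (A1).

\begin{lemma}\label{lem:adm}
{\rm(i)} If $\alpha$ is of Roth type, there are $c$ and $D$ such that $(\alpha,d_0)$ is admissible for all small $d_0$.

{\rm(ii)} Let $a>b$, and let $\alpha_m$ have continued fraction $[0;2,m,1,1,1,\dots]$. There are $c$, $D$ and numbers $d_0(m)\to0$ such that, for large $m$, the pair $(\alpha_m,d_0(m))$ is admissible and $L\ge c$.
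\end{lemma}

\begin{proof}
Let $q_i$ be the denominators of the convergents of $\alpha$, and let $Q(d)$ be the first $q_i\ge2/d$. Any $q_i$ consecutive points of an orbit leave gaps shorter than $2/q_i$. This gives the first property in (A3).

(i) We have $q_i\le\|q_{i-1}\alpha\|^{-1}\le q_{i-1}^{1+o(1)}$, so $Q(d)\le d^{-1-o(1)}$. Hence $\|j\alpha\|\ge d^{1+o(1)}$ for $0<j\le12Q(d)$, and (A3) holds for a suitable $D$. Conditions (A1) and (A2) follow from \eqref{angle} and the analyticity of $\Gamma_0$.

(ii) As $m\to\infty$ we have $\lambda\to b$ and $k\to1$. Write $\frac12-\alpha_m=t/(2K)$, so that $\sn(K-t)=\lambda/b$. This is equivalent to $\sn t/\dn t=\sqrt{a^2-\lambda^2}/b$. Therefore $\sinh t\to\sqrt{a^2-b^2}/b$, and $K$ is comparable to $m$.

The functions $\sn,\cn,\dn$ are bounded by $1$ and solve a polynomial differential system. So their derivatives of order $j$ are bounded by $C^jj!$, uniformly in $k$. The same holds for $\log\dn$ and $j\ge1$, because $|(\log\dn)'|\le1$ and $(\log\dn)''(t)=\dn^2(t+K)-\dn^2t$. Since $\Gamma_0'=-4K\dn\cdot(a\cn+ib\sn)$, we get $[\log\Gamma_0']_r\le CKr$ for $Kr\le1$.

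Take $d_0=c'/K$ with a small constant $c'$. Then (A1) and (A2) hold, $L=4ac'$, and $d_0\le1/q_2$. For $i\ge2$ we have $q_{i+1}\le2q_i\le q_{i+2}$. Hence $Q(d)=q_i\le4/d$ for $d\le d_0$, and for $0<j\le12q_i$,
\[
\|j\alpha_m\|\ge\|q_{i+7}\alpha_m\|\ge 2^{-9}/q_i\ge2^{-11}d.
\]
So (A3) holds with $D(d)=2^{11}+\log(1/d)$.
\end{proof}

From now on $C$ and $c'$ denote positive constants that depend only on $\cE$, $c$ and $D$. A subscript indicates an additional dependence. Both theorems will follow from the next statement.

\begin{proposition}\label{prop:main}
Let $(\alpha,d_0)$ be admissible, with $d_0$ small enough in terms of $\cE$, $c$ and $D$. There is a $C^\infty$ function $\nu$ on $\cE$, supported in $\Gamma_0([-d_0,d_0])$, with
\[
\|\nu\|_{C^k}\le C_k\,d_0^{5/2}L^{-k}\qquad(k\ge1),
\]
whose normal graph over $\cE$ bounds a table having a Denjoy curve of class $C^1$ with rotation number $\alpha$.
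\end{proposition}

\subsection{The scales}

For $n\ge0$ define
\[
\e_n=\frac1{D(d_0)^n\,D(d_n)},\qquad \rho_n=\e_n^4,\qquad d_{n+1}=\rho_nd_n,\qquad J_n=[-d_n,d_n].
\]
Then $\e_n\le1/D(d_n)$ and $\e_{n+1}\le\e_n/D(d_0)$. In particular, $\sum\e_n$ and $\sup\e_{n+1}/\e_n$ tend to $0$ with $d_0$.

\begin{lemma}\label{lem:scales}
We have $\log(1/d_n)\ge n^2$. For every $\gamma>0$,
\[
\e_n\ge\e_{n+1}\ge d_n^\gamma/C_\gamma .
\]
\end{lemma}

\begin{proof}
Put $l=\log D(d_0)\ge\log2$ and $b_n=\log(1/d_n)$. Since $\e_m\le e^{-(m+1)l}$, we have $b_n\ge2ln^2\ge n^2$. As $l\le\log D(d_n)$,
\[
\log(1/\e_n)=nl+\log D(d_n)\le\sqrt{b_n\log D(d_n)}+\log D(d_n)\le\gamma b_n+C_\gamma .
\]
Apply this to $n$ and to $n+1$, and use $d_{n+1}=\e_n^4d_n$.
\end{proof}

\section{Long chains of reflections}\label{sec:chain}

Let $S_0,\dots,S_{N-1}$ be smooth functions on $[-2,2]^2$. We study the equations
\begin{equation}\label{EL}
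\partial_2S_{j-1}(s_{j-1},s_j)+\partial_1S_j(s_j,s_{j+1})=0,\qquad0<j<N,
\end{equation}
with prescribed $s_0=u$ and $s_N=v$. We assume that every constant sequence solves \eqref{EL}, and that
\[
\partial_1\partial_2S_j=\kappa_jH_j,\qquad\kappa_j>0,\qquad|H_j-1|_{100}\le\delta .
\]
The numbers $\kappa_j$ may vary arbitrarily with $j$. Put
\[
w=\Big(\sum_j\kappa_j^{-1}\Big)^{-1},\qquad\tau_j=\frac w{\kappa_j},\qquad t_j=\sum_{i<j}\tau_i .
\]

\begin{lemma}\label{lem:chain}
If $\delta$ is less than an absolute constant, then \eqref{EL} has a solution $s_j(u,v)$, smooth on $[-2,2]^2$, with the following properties. Here $C$ is absolute.
\begin{itemize}
\item[(a)] $s_{j+1}-s_j=\tau_j(v-u)e^{\varphi_j}$, with $|\varphi_j|_4\le C\delta$.
\item[(b)] $\partial_us_j=(1-t_j)A_j$ and $\partial_vs_j=t_jB_j$, with $|A_j-1|_2+|B_j-1|_2\le C\delta$.
\item[(c)] The functions
\begin{align*}
F^-&=\partial_1S_0(u,s_1)-\partial_1S_0(u,u),\\
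F^+&=\partial_2S_{N-1}(v,v)-\partial_2S_{N-1}(s_{N-1},v)
\end{align*}
equal $w(v-u)f^\mp$ respectively, where $f^\mp$ stands for $f^-$ in the first case and $f^+$ in the second, and $|f^\pm-1|_4\le C\delta$.
\item[(d)] $F^-du-F^+dv=dR$ for a function $R$ with $|R|\le Cw(v-u)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let
\begin{align*}
H_j^-(s,s')&=\int_0^1H_j(s,s+t(s'-s))\,dt,\\
H_j^+(s,s')&=\int_0^1H_j(s+t(s'-s),s')\,dt .
\end{align*}
Subtract from \eqref{EL} the same equation for the constant sequence $s_j$. This gives the equivalent form
\begin{equation}\label{springs}
\kappa_j(s_{j+1}-s_j)H_j^-(s_j,s_{j+1})=\kappa_{j-1}(s_j-s_{j-1})H_{j-1}^+(s_{j-1},s_j).
\end{equation}
The functions $H_j^\pm$ agree on the diagonal. Hence $\log(H_j^+/H_j^-)=(s'-s)\,e_j(s,s')$, with $|e_j|_{50}\le C\delta$.

Consider families of functions $\varphi_j(u,v)$ with $\sum\tau_je^{\varphi_j}=1$ and $|\varphi_j|_4\le1/10$. Define $s_j$ by $s_0=u$ and the formula in (a). Then $s_N=v$, each $s_j$ lies between $u$ and $v$, $[s_j]_4\le6$, and $\sum_j|s_{j+1}-s_j|_4\le C$. Set
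\begin{gather*}
\omega_j=\sum_{i<j}(s_{i+1}-s_i)\,e_i(s_i,s_{i+1})-\log H_j^-(s_j,s_{j+1}),\\
\tilde\varphi_j=\omega_j-\log\sum_i\tau_ie^{\omega_i}.
\end{gather*}
Then $\sum\tau_je^{\tilde\varphi_j}=1$ and $|\tilde\varphi_j|_4\le C\delta$. The map $\varphi\mapsto\tilde\varphi$ has Lipschitz constant $C\delta$ for the norm $\max_j\sup|\varphi_j|$. Its iterates starting from $0$ therefore converge uniformly, with all derivatives bounded, to a fixed point satisfying $|\varphi_j|_4\le C\delta$.

At the fixed point, the left side of \eqref{springs} equals
\[
w(v-u)e^{\varphi_j}H_j^-=w(v-u)\Big(\sum_i\tau_ie^{\omega_i}\Big)^{-1}\exp\sum_{i<j}(s_{i+1}-s_i)e_i .
\]
By the definition of $e_{j-1}$, the right side has the same value. This proves \eqref{EL} and (a). It also proves (c), since $F^-$ is the left side of \eqref{springs} for $j=0$ and $F^+$ is the right side for $j=N$.

For (b), differentiate $s_j=u+(v-u)\sum_{i<j}\tau_ie^{\varphi_i}$ in $v$:
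\[
\partial_vs_j=\sum_{i<j}\tau_ie^{\varphi_i}\big(1+(v-u)\partial_v\varphi_i\big).
\]
In the same way, differentiate $s_j=v-(v-u)\sum_{i\ge j}\tau_ie^{\varphi_i}$ in $u$. For (d), take
\[
R=\sum_j\big(S_j(s_j,s_{j+1})-S_j(u,u)\big)-\int_u^v\partial_2S_{N-1}(s,s)\,ds .
\]
By \eqref{EL} its differential is as stated. It vanishes on the diagonal, so the bound follows from (c).
\end{proof}

\section{Mirrors joining two families of rays}\label{sec:mirror}

Let $\gamma(x)$ be the arc-length parametrization of $\cE$. On the arc $\Gamma_0(J_0)$, let $W(x)$ be a primitive of the function $\cos\psi$ given by \eqref{angle}. By (A1), $W'$ is analytic with uniform bounds, and $c\le W'\le1-c'$.

The \emph{incoming line} $(x,y)$ is the oriented line through $\gamma(x)$, directed out of the ellipse, whose unit vector $e$ satisfies $\langle e,\gamma'(x)\rangle=W'(x)+y$. The \emph{outgoing line} $(x',y')$ is defined in the same way, but its unit vector $e'$ is directed into the ellipse. The chords of the trajectories \eqref{G0} are the lines with $y=0$ and $y'=0$.

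\begin{lemma}\label{lem:mirror}
Let $\gamma(x)\in\Gamma_0(J_0)$ and $|x'-x|,|y|,|y'|\le c'$. Then the two lines meet at a point $P=\gamma(x)+(x'-x)V$, and there is a function $Y=(x'-x)\mu$ such that
\begin{equation}\label{dY}
dY=\langle dP,e-e'\rangle+y'dx'-y\,dx .
\end{equation}
Here $V$ and $\mu$ are analytic in $(x,x',y,y')$, with uniform bounds, and $\mu\ge c'$.
\end{lemma}

\begin{proof}
For $x'=x$ and $y=y'=0$ the lines form an angle $2\psi$, which is bounded away from $0$ and $\pi$. So we can write $P=\gamma(x)+te=\gamma(x')-t'e'$, where $t$ and $t'$ are analytic and vanish for $x'=x$. Since $de\perp e$ and $de'\perp e'$,
\[
dt=\langle dP,e\rangle-(W'(x)+y)\,dx,\qquad dt'=(W'(x')+y')\,dx'-\langle dP,e'\rangle .
\]
Thus $Y=t+t'-W(x')+W(x)$ satisfies \eqref{dY} and vanishes for $x'=x$. At $x'=x$, $y=y'=0$ we have $e+e'=2\cos\psi\,\gamma'(x)$, and therefore $\partial_{x'}Y=1/\cos\psi-\cos\psi\ge c'$.
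\end{proof}

Suppose that both lines depend on a parameter and that $P$ traces a regular curve. By \eqref{dY}, this curve reflects each incoming line into the corresponding outgoing line exactly when
\begin{equation}\label{law}
dY=y'dx'-y\,dx .
\end{equation}

\section{The inductive step}\label{sec:step}

For $n\ge1$ put $Q_n=Q(d_{n-1})$, and define
\[
E_1=\emptyset,\qquad E_{n+1}=\bigcup_{|j|\le6Q_n}(2J_{n+1}+j\alpha),\qquad h_n=d_1\prod_{0<m<n}(1-\e_m).
\]
For small $d_0$ we have $h_n\ge d_1/2$.

At stage $n$ we have a table $\Omega_n$, bounded by the normal graph of $\nu_1+\dots+\nu_{n-1}$ over $\cE$, and an $\alpha$-parametrization $\Gamma_n$ of it. Let $X_n(\theta)$ be the arc-length coordinate of the normal projection of $\Gamma_n(\theta)$ to $\cE$. Define the circle diffeomorphism $g_n$ by $g_n(X_n(\theta))=X_n(\theta+\alpha)$. We require three properties.

\begin{itemize}
\item[(H1)] $[\log\Gamma_n']_r\le1$ everywhere for $r=d_n\e_{n-1}^3$, and outside $E_n$ for $r=d_{n-1}\e_{n-1}^3$.
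\item[(H2)] There is a map $\chi_n:J_{n-1}\to J_0$ such that
\[
\Gamma_n(\theta+j\alpha)=\Gamma_0(\chi_n(\theta)+j\alpha)\qquad(\theta\in J_{n-1},\ |j|\le1).
\]
It satisfies $\chi_n'\ge\e_{n-1}d_1/(4d_{n-1})$, and $\chi_n(d_ns)=h_ns$ for $|s|\le1$.
\item[(H3)] $\|\nu_1+\dots+\nu_{n-1}\|_{C^2}+\|g_n-g_1\|_{C^0}\le c_0$.
\end{itemize}
The small constant $c_0$ is fixed once and for all. It ensures that the curvature of $\partial\Omega_n$ is positive. It also ensures that chords whose ends are within $c_0$ of $\Gamma_n(\theta)$ and $\Gamma_n(\theta+\alpha)$ have their lengths, and the sines of their angles with the boundary, bounded below.

Stage $1$ is the ellipse, with $\Gamma_1=\Gamma_0$ and $\chi_1=\mathrm{id}$.

\begin{proposition}\label{prop:step}
Let $d_0$ be small enough, independently of $n$, and assume {\rm(H1)--(H3)} at stage $n$. Then there is a stage $n+1$ satisfying {\rm(H1)} and {\rm(H2)}, with $\nu_n$ supported in $\Gamma_0(J_0)$. Writing $m_n=\min|\Gamma_n'|$, we have
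\begin{gather}
\|\nu_n\|_{C^k}\le C_k\,d_{n-1}^{5/2}L^{-k}\quad(k\ge1),\qquad\|g_{n+1}-g_n\|_{C^0}\le C\e_{n-1},\label{est1}\\
m_{n+1}\ge c'\e_nm_n,\qquad\|\log g_{n+1}'-\log g_n'\|_{C^0}\le\frac{C\,d_{n-1}^3}{\e_n^5\,(d_nm_n)^2}.\label{est2}
\end{gather}
\end{proposition}

The proof takes up the rest of this section. We write $\e=\e_n$, $\rho=\rho_n$, $Q=Q_n$, and
\[
G_j(s)=\Gamma_n(d_ns+j\alpha),\qquad\ell_j=|G_j'(0)| .
\]

\subsection{The chains}

By (A3), the points $j\alpha$ with $|j|\le6Q$ are at mutual distance at least $d_{n-1}\e_{n-1}$. In particular, the intervals $2J_n+j\alpha$ are disjoint. For $n\ge2$, the same fact at the previous stage gives $12Q_{n-1}\le\e_{n-2}^3/d_{n-1}$, and so $6Q_{n-1}<Q-1$.

Now let $Q-1\le|j|\le6Q$. The interval of radius $d_{n-1}\e_{n-1}^3=d_n/\e_{n-1}$ around $j\alpha$ does not meet $E_n$. By (H1),
\begin{equation}\label{flat}
[\log G_j']_{1/\e_{n-1}}\le1\quad\text{for }|s|\le1/\e_{n-1}.
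\end{equation}
So $|G_j'|$ is comparable to $\ell_j$ on this range of $s$. As the perimeter is bounded,
\begin{equation}\label{small}
\ell_j\le C\e_{n-1},\qquad[G_j]_{1/\e_{n-1}}\le C,\qquad\sum_{Q\le j\le6Q}\ell_j\le C .
\end{equation}

By (A3) we can choose integers $N_i\in[(2i-1)Q,\,2iQ)$, for $i=1,2,3$, with $\|N_i\alpha\|\le d_{n-1}/2$. We call them \emph{nodes}. Then $2J_n+N_i\alpha\subset J_{n-1}$. By (H2), the arc $G_{N_i}([-2,2])$ lies on $\cE$, and the chords arriving at it and leaving it are the original ones. By (H2) and (A2),
\begin{equation}\label{big}
\Lambda:=\min_i\ell_{N_i}\ge c'\,\frac{d_n\e_{n-1}d_1}{d_{n-1}}\,|\Gamma_0'(0)|\ge c'\e^9L .
\end{equation}

Put $S_j(s,s')=|G_j(s)-G_{j+1}(s')|$ for $N_1\le j<N_3$. Then \eqref{EL} is the law of reflection, and it holds for constant sequences. If $\psi,\psi'$ are the angles of the chord with the boundary,
\[
\partial_1\partial_2S_j=|G_j'(s)|\,|G_{j+1}'(s')|\,\frac{\sin\psi\sin\psi'}{S_j}.
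\]
The last factor is a positive analytic function of the two points and of the two tangent directions, which stay in a fixed compact set by (H3) and \eqref{small}. Hence \eqref{flat} and \eqref{small} give $[\log\partial_1\partial_2S_j]_{1/\e_{n-1}}\le C$. So the hypotheses of Lemma \ref{lem:chain} hold with $\delta=C\e_{n-1}$, and $\kappa_j=\partial_1\partial_2S_j(0,0)$ is comparable to $\ell_j\ell_{j+1}$.

We apply that lemma to the chain from $N_1$ to $N_2$ and to the chain from $N_2$ to $N_3$. We mark the resulting objects by the indices $1$ and $2$. Each chain has $N\ge Q$ links. By \eqref{small} and the convexity of $t\mapsto t^{-2}$,
\[
\sum_j\frac1{\ell_j\ell_{j+1}}\ge\sum_j\frac4{(\ell_j+\ell_{j+1})^2}\ge c'N^3 .
\]
Therefore
\begin{equation}\label{soft}
w_1,w_2\le C\,d_{n-1}^3 .
\end{equation}
The small parameter of the construction is $\zeta=d_{n-1}^3/\Lambda$. By \eqref{big}, the bound $L\ge c\,d_0$ and Lemma \ref{lem:scales},
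\begin{equation}\label{zeta}
\zeta\,\e^{-6}\le C\,d_{n-1}^2\,\e^{-15}\le C\,d_{n-1}.
\end{equation}

\subsection{The equation for the mirrors}

Let $\xi\in[-1,1]^3$, and let $z\in\R^3$ be small. To the three nodes we assign the pairs of parameters
\[
(s_1^-,s_1^+)=(\xi_1,\xi_1+z_1),\quad(s_2^-,s_2^+)=(\xi_2,\xi_2+z_2),\quad(s_3^-,s_3^+)=(\xi_3-z_3,\xi_3).
\]
Solve chain $i$ with end values $(u_i,v_i)=(s_i^+,s_{i+1}^-)$, for $i=1,2$.

At node $i$ we then have an incoming line through $G_{N_i}(s_i^-)$ and an outgoing line through $G_{N_i}(s_i^+)$. The incoming line at node $1$ and the outgoing line at node $3$ are the original chords. The other four lines are the first and last chords of the two chains. The derivatives of the chord length are $-\cos\psi$ and $\cos\psi'$ per unit of arc length. So, in the coordinates of Section \ref{sec:mirror}, the first and the last chord of a chain satisfy
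\[
y'dx'=-F^-du,\qquad y\,dx=-F^+dv .
\]
By Lemma \ref{lem:chain}(c) and \eqref{soft}, all the coordinates $y,y'$ are functions of $(\xi,z)$ whose norms $|\cdot|_1$ are at most $C\zeta$.

Let $P_i$ and $Y_i$ be given by Lemma \ref{lem:mirror} at node $i$. Using \eqref{flat}, we obtain
\begin{equation}\label{PY}
P_i=G_{N_i}(s_i^-)+\ell_{N_i}z_iV_i(\xi,z),\qquad Y_i=\ell_{N_i}z_i\,\mu_i(\xi,z),
\end{equation}
where $|V_i|_1+|\mu_i|_1\le C$ and $\mu_i\ge c'$. The law \eqref{law} at the three nodes reads
\begin{equation}\label{system}
dY_1=-F_1^-du_1,\qquad dY_2=F_1^+dv_1-F_2^-du_2,\qquad dY_3=F_2^+dv_2 .
\end{equation}
Divide the $i$-th equation by $\ell_{N_i}$. The matrix of the coefficients of $dz$ is then $\operatorname{diag}(\mu_i)+O(|z|+\zeta)$, which is invertible. So, for $|z|\le c'$, the system \eqref{system} is equivalent to
\begin{equation}\label{ode}
dz=\Big(\Phi_0+\sum_iz_i\Phi_i\Big)\,d\xi,\qquad|\Phi_0|_{1/2}\le C\zeta,\quad|\Phi_i|_{1/2}\le C ,
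\end{equation}
where the matrices $\Phi_0,\dots,\Phi_3$ depend on $(\xi,z)$. Moreover $\Phi_0=0$ when $z=0$ and $\xi_1=\xi_2=\xi_3$, because all the $F_i^\pm$ vanish there.

We now choose the path $\xi(s)$. Define
\[
r=r(s)=\begin{cases}\rho\e^2,&|s|<2\rho,\\ \e^2,&2\rho\le|s|\le1.\end{cases}
\]
Lemma \ref{lem:sigma} provides an odd diffeomorphism $\sigma$ of $[-1,1]$, equal to the identity near $\pm1$, such that
\begin{equation}\label{sigma}
\sigma(\rho s)=(1-\e)s\ \ (|s|\le1),\qquad\frac\e2\le\sigma'\le\frac{\e^2}{r},\qquad[\log\sigma']_r\le1 .
\end{equation}
Fix functions $\beta_1,\beta_2$ supported in $(-1,1)$, independent of $n$ and of finite norm \eqref{norm} for some radius, such that
\[
\beta_1=1\ \text{ and }\ \beta_2=0\ \text{ on }[-\tfrac14,\tfrac14],\qquad\int\beta_1=0,\qquad\int\beta_2=1 .
\]
For $p=(p_1,p_2)$ in a fixed small square centred at $0$, put
\[
\eta(s)=s+p_1\beta_1(s)+p_2\beta_2(s),\qquad\xi(s)=(\sigma(s),\eta(s),s).
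\]
The square is chosen so that $1/2\le\eta'\le2$.

Let $z(s)$ solve \eqref{ode} along this path, with $z(-1)=0$. Dots will denote derivatives in $s$. Since $\int|\dot\xi|\le6$, Gronwall's inequality shows that $z$ exists on $[-1,1]$ and that $|z|\le C\zeta$. We claim that
\begin{equation}\label{zbound}
|z|_r\le C\zeta,\qquad|\dot z|_r\le C\zeta/\rho .
\end{equation}
Indeed, \eqref{sigma} gives $|\dot\xi|_r\le C\e^2/r$ and $[\xi]_r\le C\e^2$. Suppose that the sum defining $[z]_r$, truncated at order $m$, is at most $\zeta$. By \eqref{ode}, the sum defining $|\dot z|_r$, truncated at order $m$, is at most $C\zeta\e^2/r$. Hence the sum defining $[z]_r$, truncated at order $m+1$, is at most $C\zeta\e^2\le\zeta$. The claim follows by induction on $m$.

By \eqref{zeta}, \eqref{sigma} and \eqref{zbound}, each of the six functions $\varsigma=s_i^\pm$ satisfies
\begin{equation}\label{good}
\dot\varsigma\ge c'\e,\qquad[\varsigma]_r\le C\e^2,\qquad[\log\dot\varsigma]_r\le C .
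\end{equation}

\subsection{Closing up the mirrors}

We choose $p$ so that $z(1)=0$. Integrating the first and the third equation in \eqref{system} gives $Y_1(1)=-w_1I_1(p)$ and $Y_3(1)=w_2I_2(p)$, where
\[
I_1=\int_{-1}^1(v_1-u_1)f_1^-\,du_1,\qquad I_2=\int_{-1}^1(v_2-u_2)f_2^+\,dv_2 .
\]
The function $\sigma$ is odd, and $d\sigma$ has mass $2-2\e$ on $[-\rho,\rho]$, out of a total mass $2$. By Lemma \ref{lem:chain}(c), \eqref{zeta} and \eqref{zbound},
\begin{align*}
I_1&=\int(\eta-\sigma)\,d\sigma+O(\e_{n-1})=2p_1+O(\e_{n-1}),\\
I_2&=\int(s-\eta)\,ds+O(\e_{n-1})=-p_2+O(\e_{n-1}).
\end{align*}
Both depend continuously on $p$. By the Poincar\'e--Miranda theorem they have a common zero in the square, and we fix such a $p$. Then $z_1(1)=z_3(1)=0$ by \eqref{PY}.

By \eqref{system} and Lemma \ref{lem:chain}(d), the sum $Y_1+Y_2+Y_3+R_1+R_2$ is constant along the solution, and it vanishes at $s=-1$. At $s=1$ this gives
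\[
\ell_{N_2}z_2\mu_2=-R_2(1+z_2,1)=O(w_2z_2^2).
\]
Thus $|z_2(1)|\le C\zeta|z_2(1)|^2$, and so $z_2(1)=0$. Near $s=\pm1$ the three components of $\xi$ coincide, so $z=0$ is a solution there. By uniqueness, $z$ vanishes identically near $\pm1$.

\subsection{The new table}

For $|s|\le1$ and $0\le j\le N_3$, define
\[
\Gamma_{n+1}(d_ns+j\alpha)=\begin{cases}P_i(s),&j=N_i,\\ G_j(\varsigma_j(s)),&j\text{ is not a node}.\end{cases}
\]
Here $\varsigma_j=\sigma$ for $0\le j<N_1$. For $N_i<j<N_{i+1}$, the number $\varsigma_j(s)$ is the corresponding point of the solution of chain $i$ with end values $(u_i(s),v_i(s))$.

For $-N_3\le j\le0$ we make the same construction for the time-reversed parametrization $\theta\mapsto\Gamma_n(-\theta)$, with its own parameters $p$. All our hypotheses are symmetric under this reversal. As $\sigma$ is odd, the two definitions agree for $j=0$. Elsewhere we set $\Gamma_{n+1}=\Gamma_n$. The intervals involved are disjoint and nothing has changed near their ends, so $\Gamma_{n+1}$ is smooth. The estimates below are written for $j\ge0$.

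All the functions $\varsigma_j$ satisfy \eqref{good}. Inside a chain this follows from Lemma \ref{lem:chain}(b), which writes $\dot\varsigma_j$ as a sum of two positive terms,
\[
\dot\varsigma_j=(1-t)A\,\dot u_i+tB\,\dot v_i,\qquad0<t<1 .
\]
The logarithm of each term has bounded seminorm $[\cdot]_r$. The function $\log(e^{X}+e^{X'})$ has derivatives of order $k\ge1$ bounded by $C^kk!$ on all of $\R^2$, so $[\log\dot\varsigma_j]_r\le C$. At a node, \eqref{PY} and \eqref{zbound} give
\begin{equation}\label{node}
\dot P_i=G_{N_i}'(s_i^-)\,\dot s_i^-\,(1+\omega),\qquad|\omega|_r\le C\zeta\e^{-5}.
\end{equation}
In particular $\Gamma_{n+1}$ is regular, and $m_{n+1}\ge c'\e m_n$.

Away from the nodes we have only reparametrized arcs of $\partial\Omega_n$. At a node, an arc of $\cE$ is replaced by the curve $P_i$. Let $(x(s),\nu(s))$ be the normal coordinates of $P_i(s)$ with respect to $\cE$. By \eqref{PY}, \eqref{zbound}, \eqref{good} and \eqref{node},
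\[
|\nu|_r\le C\ell_{N_i}\zeta,\qquad\dot x\ge c'\ell_{N_i}\e,\qquad[\log\dot x]_r\le C .
\]
So the new arc is a normal graph. Since $r\ge\e^6$, each application of $d/dx=\dot x^{-1}d/ds$ costs a factor of order $(\ell_{N_i}\e^7)^{-1}$. Let $\nu_n$ be the sum of the six functions obtained at the nodes $\pm N_i$. For $k\ge1$, \eqref{big} and Lemma \ref{lem:scales} give
\[
\|\nu_n\|_{C^k}\le C_k\,d_{n-1}^3(\Lambda\e^7)^{-k}\le C_k\,d_{n-1}^3(\e^{16}L)^{-k}\le C_k\,d_{n-1}^{5/2}L^{-k}.
\]
For $k=2$ this is at most $Cd_{n-1}^{1/2}$. Hence $\Gamma_{n+1}$ bounds a table $\Omega_{n+1}$.

The map $\Gamma_{n+1}$ is an $\alpha$-parametrization. Indeed, the law of reflection holds inside the chains by \eqref{EL}, and at the nodes by \eqref{system}. At all other points it holds because the two adjacent chords lie on the lines of an old trajectory.

\subsection{Verification of the remaining properties}

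Property (H2) holds with $\chi_{n+1}(d_ns)=h_n\sigma(s)$, by \eqref{sigma} and because $N_1\ge2$.

We turn to (H1). Where nothing was changed, it follows from (H1) at stage $n$, since $\e_n\le\e_{n-1}$. On a modified interval, in the variable $s$, the function $\log\Gamma_{n+1}'$ equals, up to a constant,
\[
(\log G_j')\circ\varsigma+\log\dot\varsigma+\log(1+\omega).
\]
Here $\varsigma=\varsigma_j$ and $\omega=0$ if $j$ is not a node, and $\varsigma=s_i^-$ at node $i$. By (H1) at stage $n$ we have $[\log G_j']_{\e_{n-1}^3}\le1$. By \eqref{good} we have $[\varsigma]_{\e r}\le C\e^3$ and $[\log\dot\varsigma]_{\e r}\le C\e$. So the seminorm of the sum at radius $\e r$ is at most
\[
C(\e_n/\e_{n-1})^3+C\e_n\le1 .
\]
In the variable $\theta$, the radius $\e r$ equals $d_{n+1}\e_n^3$ for $|s|<2\rho$, and $d_n\e_n^3$ otherwise. This is (H1) at stage $n+1$.

It remains to compare $g_{n+1}$ with $g_n$. Extend the definition of $\varsigma_j$ to all $|j|\le N_3+1$ by
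\[
X_{n+1}(d_ns+j\alpha)=X_n(d_n\varsigma_j(s)+j\alpha).
\]
At node $i$ this gives $\|\varsigma_{N_i}-s_i^-\|_{C^1}\le C\zeta/\rho$. The two circle maps differ only on the arcs $X_n(J_n+j\alpha)$ for which $\varsigma_{j+1}\ne\varsigma_j$. For such $j$ we have $Q-1\le|j+1|\le6Q$, and both maps take their values in $X_n(J_n+(j+1)\alpha)$. This arc has length at most $C\e_{n-1}$ by \eqref{small}, which completes the proof of \eqref{est1}.

At the point $X_n(d_n\varsigma_j(s)+j\alpha)$,
\[
\frac{g_{n+1}'}{g_n'}=\frac{\dot\varsigma_{j+1}}{\dot\varsigma_j}\cdot\frac{X_n'(d_n\varsigma_{j+1}+(j+1)\alpha)}{X_n'(d_n\varsigma_j+(j+1)\alpha)} .
\]
Put $\tau=d_{n-1}^3/(d_nm_n)^2$. All the weights $\tau_j$ of the chains, and also $\zeta$, are at most $C\tau$. So Lemma \ref{lem:chain}(a) gives $\|\varsigma_{j+1}-\varsigma_j\|_{C^1}\le C\tau/\rho$. Since $\dot\varsigma_j,\dot\varsigma_{j+1}\ge c'\e$, the logarithm of the first factor is $O(\tau\e^{-5})$. By \eqref{flat}, so is the logarithm of the second. This proves \eqref{est2} and Proposition \ref{prop:step}.\qed

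\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By \eqref{est1} and (A2), the left side of (H3) is at most $C\sum_{m\ge0}(d_m^{1/2}+\e_m)$ at every stage. This is less than $c_0$ when $d_0$ is small. So the induction continues for all $n$.

The series $\nu=\sum\nu_n$ converges in every $C^k$, and its sum satisfies the stated bounds. Its normal graph bounds a table $\Omega$.

By \eqref{est2} and $\rho_m=\e_m^4$,
\[
m_n\ge m_1(c')^{n-1}(d_n/d_1)^{1/4}.
\]
By Lemma \ref{lem:scales}, this is $d_n^{1/4+o(1)}$ as $n\to\infty$. The same lemma gives $\e_n=d_n^{o(1)}$ and $d_{n-1}=d_n^{1+o(1)}$. So \eqref{est2} yields
\[
\|\log g_{n+1}'-\log g_n'\|_{C^0}\le d_n^{1/2-o(1)},
\]
which is summable. Hence $g_n$ converges in $C^1$ to a $C^1$ diffeomorphism $g$. It has rotation number $\alpha$, like every $g_n$.

The law of reflection at the points with coordinates $g_n^{-1}(x)$, $x$, $g_n(x)$ passes to the limit. So the chords from $x$ to $g(x)$ form an invariant curve of $\Omega$, of class $C^1$, whose circle map is $g$.

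Let $I$ be the open arc of $\cE$ given by $\Gamma_0((-d_1/2,d_1/2))$. By (H2) we have $I\subset X_n(J_n)$ for every $n$. Hence $g_n^j(I)\subset X_n(J_n+j\alpha)$, and this arc is disjoint from $I$ for $0<|j|\le6Q_n$. Since $Q_n\to\infty$ and $I$ is open, $g^j(I)\cap I=\emptyset$ for all $j\ne0$. So $I$ is a wandering interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Proposition \ref{prop:main} to the pairs of Lemma \ref{lem:adm}(i), and let $d_0\to0$. Since $L\ge c\,d_0$, we get $\|\nu\|_{C^2}\le Cd_0^{1/2}\to0$. The length of the arc $\Gamma_0([-d_0,d_0])$ also tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose first that $\cE$ is not a circle. Apply Proposition \ref{prop:main} to the pairs of Lemma \ref{lem:adm}(ii). Each $\alpha_m$ is of constant type. Since $L\ge c$, we get $\|\nu\|_{C^k}\le C_k\,d_0(m)^{5/2}\to0$ for every $k$. A circle is a $C^\infty$-limit of non-circular ellipses, so this case follows by a diagonal argument.
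\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Write $g$ in the arc-length of $\partial\Omega$. Let $\psi$ and $\psi'$ be the angles of the chord from $x$ to $g(x)$ with the boundary; they are $C^1$ functions of $x$. The point where this chord touches the envelope divides it in the ratio $\sin\psi:g'(x)\sin\psi'$. So this point depends continuously on $x$. If the resulting closed curve had finite length, then the ratio, and hence $\log g'$, would have bounded variation. By Denjoy's theorem, $g$ would then have no wandering interval.
\end{proof}

\appendix

\section{Gevrey norms}\label{app:gevrey}

The norms \eqref{norm} are a variant of those in \cite{MS}. The following rules hold at each point.

\begin{itemize}
\item[(G1)] $|fg|_r\le|f|_r\,|g|_r$. Consequently $|e^f|_r\le|e^f|\exp[f]_r$.
\item[(G2)] If $[g]_r\le R$ at $x$, then $[f\circ g]_r$ at $x$ is at most $[f]_R$ at $g(x)$.
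\item[(G3)] $[f]_{tr}\le t\,[f]_r$ for $t\le1$. Also $[f]_r\le r\,|Df|_r$ and $|Df|_{r/2}\le3\,[f]_r/r$.
\item[(G4)] If $\|D^kf\|\le C^kk!$ for all $k\ge1$, then $[f]_R\le e^{CR}-1$ for every $R$.
\end{itemize}

Rule (G1) follows from the Leibniz formula. Rules (G3) and (G4) follow by comparing terms, using $(k+1)^22^{-k}\le3$. For (G2), the Fa\`a di Bruno formula gives
\[
\frac{\|D^k(f\circ g)\|}{k!}\le\sum_m\frac{\|D^mf\|}{m!}\sum_{\substack{k_1+\dots+k_m=k\\ k_i\ge1}}\ \prod_i\frac{\|D^{k_i}g\|}{k_i!},
\]
and we divide by $k!\ge m!\,k_1!\cdots k_m!$.

Rules (G1) and (G2) remain valid when all sums are truncated at the same order. The inequality $[f]_r\le r|Df|_r$ remains valid when the left side is truncated at order $m+1$ and the right side at order $m$.

By (G2) and (G4), applying a fixed analytic function to a map with bounded seminorm and with values in a fixed compact set produces a map with bounded seminorm. Finally, cut-off functions of finite norm exist. They can be built from $\exp(-1/(s(1-s)))$, whose derivatives on $(0,1)$ are bounded by $C^kk!^2$.

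\section{The stretching diffeomorphism}

\begin{lemma}\label{lem:sigma}
For small $\e>0$ and $\rho=\e^4$, there is an odd smooth diffeomorphism $\sigma$ of $[-1,1]$, equal to the identity near $\pm1$, that satisfies \eqref{sigma}.
\end{lemma}

\begin{proof}
Fix a non-increasing function $B$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $[B]_{r_0}<\infty$ for some $r_0>0$. For $m\in[\e/2,2\e]$, define an odd function $\sigma$ by prescribing, for $s\ge0$,
\[
\log\sigma'(s)=\log m+\log\Big(\frac{1-\e}{\rho m}\Big)B\Big(\frac{s-\rho}{\rho\e/4}\Big)+\log\Big(\frac1m\Big)B\Big(\frac{1-\e/8-s}{\e/8}\Big).
\]
Then $\sigma'=(1-\e)/\rho$ on $[0,\rho]$, and $\sigma'=1$ near $1$. Moreover $m\le\sigma'\le1/\rho$ everywhere, and $\sigma'\le1$ for $s\ge2\rho$.

For $m=\e/2$ we have $\sigma(1)\le(1-\e)+\e/4+\e/4+\e/2=1$. For $m=2\e$ we have $\sigma(1)\ge1-\e+2\e(1-\rho)>1$. So we can choose $m$ with $\sigma(1)=1$.

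The first transition takes place in $|s|<2\rho$ and has width $\rho\e/4$. The second takes place in $|s|\ge2\rho$ and has width $\e/8$. In both, $\log\sigma'$ changes by $O(\log(1/\e))$. By (G3), $[\log\sigma']_{r(s)}\le C\e\log(1/\e)\le1$.
\end{proof}

\end{document}
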